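\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakq}{\mathfrak{q}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}

\title{The maximal length of a fiber of a general projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A general linear projection of a smooth complex projective $n$-fold to $\bbP^{n+c}$ has at most $n/c+1$ points in each fiber, but Lazarsfeld showed that the length of a fiber can be far larger. We prove that for each fixed $c\geq 1$, the largest possible length has exact order $2^{\sqrt n}n^{-c/4}$.

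For projections onto hypersurfaces we also find the leading constant. The largest length is asymptotic to $\binom{b+1}{\lfloor (b+1)/2\rfloor}$, where $b$ is the largest integer with $b(b+1)\leq n$. It is equal to this number when $n=b(b+1)$ and $b$ is large.
\end{abstract}

\maketitle

\section{Introduction}

General projection is a classical way to replace a projective variety by one of small codimension. Let $X\subset\bbP^r$ be a smooth complex projective variety of dimension $n$, and let $\pi\colon X\to\bbP^{n+c}$ be a general linear projection, where $c\geq1$ and $r\geq n+c$. The fibers of $\pi$ are finite schemes, and they control the singularities of the image. The goal of this paper is to determine how long these fibers can be.

Mather's transversality theorem \cite{Mat} implies that each fiber has at most $n/c+1$ distinct points. When $n$ is small, the same bound holds for the length. Beheshti and Eisenbud \cite{BE} found an invariant of the fiber that is at most $n/c+1$ in every dimension, and that agrees with the length in many cases, including local complete intersections. Further results on the multiple loci of general projections are due to Gruson and Peskine \cite{GP} and to Ran \cite{Ran}.

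The length itself behaves quite differently. Let $b_0=b_0(n,c)$ be the largest integer such that
\[
b_0(b_0+c)\leq n.
\]
Lazarsfeld \cite[Section 7.2.C]{Laz} observed that if the embedding of $X$ is sufficiently positive, then $d\pi$ has a kernel of dimension at least $b_0$ at some point. For $c=1$, the fiber through this point has length at least $\binom{b_0+1}{\lfloor(b_0+1)/2\rfloor}$; see also \cite{BE}. For example, a fiber of length at least $70$ occurs when $n=56$. This leaves the question of how large the length can actually become. We are not aware of an earlier upper bound of comparable size.

Write $\ell_c(X)$ for the largest length of a fiber of $\pi$. By semicontinuity, it does not depend on the general projection chosen. Define
\[
\lambda(n,c)=\sup_X\ell_c(X),
\]
where $X$ ranges over all smooth projective $n$-folds, in all embeddings. Our main result says that Lazarsfeld's fibers are asymptotically the longest ones.

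\begin{theorem}\label{thm:hypersurface}
Let $c=1$. As $n\to\infty$, we have
\[
\lambda(n,1)=(1+o(1))\binom{b_0+1}{\lfloor(b_0+1)/2\rfloor}.
\]
Moreover, for all sufficiently large $b$,
\[
\lambda\bigl(b(b+1),1\bigr)=\binom{b+1}{\lfloor(b+1)/2\rfloor}.
\]
\end{theorem}

In higher codimension we find the order of growth, although not the leading constant.

\begin{theorem}\label{thm:general}
For each $c\geq1$ there is a constant $\gamma_c>0$ such that, as $n\to\infty$,
\[
\gamma_c\,\frac{2^{b_0}}{b_0^{c/2}}\leq\lambda(n,c)\leq(1+o(1))\left(\frac{8c}{\pi}\right)^{c/2}\frac{2^{b_0}}{b_0^{c/2}}.
\]
In particular, $\lambda(n,c)$ has exact order $2^{\sqrt n}n^{-c/4}$.
\end{theorem}

The lower bounds in both theorems hold for every $X$ such that $\Omega^1_X(1)$ is ample.

There are two obstacles to proving an upper bound. The first is that the projections of a fixed $X$ form only a small family of maps. Mather's theorem gives transversality to a special class of strata, the modular ones, so one cannot simply count conditions in a jet space. In Section~\ref{sec:hilb} we overcome this by proving the following.

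\begin{theorem}\label{thm:hilb}
Let $\ell=\ell_c(X)$. Some projection $X\to\bbP^{n+c}$ has a fiber $Z$ of length $\ell$ such that
\[
\dim_{[Z]}\Hilb^\ell(X)\geq(n+c)(\ell-1).
\]
\end{theorem}

The bound of \cite{BE} amounts to the same inequality for the Zariski tangent space of the Hilbert scheme. We need it for the dimension.

The second obstacle is local. A kernel of dimension $b_0$ uses $b_0(b_0+c)$ of the $n$ available conditions. Up to about $2\sqrt n$ conditions remain, and we must show that they cannot increase the length by much. In Section~\ref{sec:square} we do this for systems with as many equations as unknowns. In Section~\ref{sec:torus} we reduce the general case to that one, using equivariant cohomology. Section~\ref{sec:lower} contains the lower bounds, and Section~\ref{sec:proof} completes the proofs.

\section{Relationship to Hilbert schemes}\label{sec:hilb}

In this section we prove Theorem~\ref{thm:hilb} and use it to reduce to a local problem. Set $p=n+c$. The argument below with a submodule that is complemented by constants goes back to Mather \cite{Mat}; compare \cite{BE}. The additional point is that this whole submodule is tangent to an actual flat family.

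\begin{proof}[Proof of Theorem~\ref{thm:hilb}]
The pairs $(\pi,y)$ such that $\pi^{-1}(y)$ has length $\ell$ form a constructible set that dominates the space of projections. By generic smoothness, it has a holomorphic section $y(\pi)$ near some projection $\pi_0$. The finite schemes $\pi^{-1}(y(\pi))$ have constant length over a smooth base, so they form a flat family. Let $Z$ be the member corresponding to $\pi_0$, and let $A=\calO_Z$.

Choose coordinates in which $y(\pi_0)=(1:0:\dots:0)$. Work in the affine chart of $\bbP^r$ where the first linear form defining $\pi_0$ is nonzero, with coordinates $u_1,\dots,u_r$. Write $\pi_0=(f_1,\dots,f_p)$ on this chart. Restricting the above family, we obtain a flat deformation of $Z$ with equations
\[
F_i=f_i+\sum_{j=1}^r s_{ij}u_j-y_i(s),\qquad 1\leq i\leq p,
\]
where $s=(s_{ij})$ and $y(0)=0$.

Let $R$ be the completion of $\calO_X$ along $Z$. Recall that $R[[s]]/(F)$ is flat over $\bbC[[s]]$ if and only if every relation among the $f_i$ in $R$ lifts to a relation among the $F_i$ in $R[[s]]$. Choose $\varphi_1,\dots,\varphi_\ell\in R$ that map to a basis of $A$, and consider the continuous $R$-algebra homomorphism
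\[
R[[s]]\longrightarrow R[[t]],\qquad s_{ij}\longmapsto\sum_{k=1}^{\ell}t_{ijk}\varphi_k.
\]
It carries a lift of a relation to a lift of the same relation. Hence the images of the $F_i$ define a flat deformation of $Z$ over $\bbC[[t]]$, and so a map from a smooth formal germ to $(\Hilb^\ell(X),[Z])$.

The tangent space $\Hom(I_Z,A)$ of the Hilbert scheme embeds in $A^p$ by evaluation on the $f_i$. Let $e_1,\dots,e_p$ be the standard basis of $A^p$. The differential of our map sends $\partial/\partial t_{ijk}$ to $\varphi_kv_{ij}$, where
\[
v_{ij}=u_je_i-\frac{\partial y}{\partial s_{ij}}(0).
\]
So its image is the $A$-submodule $M$ generated by the $v_{ij}$. The formula for $v_{ij}$ shows that $M+\bbC^p$ is stable under multiplication by each $u_j$. The $u_j$ generate the algebra $A$, and therefore $M+\bbC^p=A^p$. Thus $\dim M\geq p(\ell-1)$.

Finally, restrict to a smooth formal subgerm of dimension $\dim M$ on which the differential is injective. This subgerm embeds in the Hilbert scheme, which proves the theorem.
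\end{proof}

We now introduce the local invariants. Let $\calO_b=\bbC[[x_1,\dots,x_b]]$, with maximal ideal $\frakm$. For a tuple $g$ of elements of $\frakm$, set $\len(g)=\dim\calO_b/(g)$. By Nakayama's lemma, $\len(g)\geq\ell$ if and only if $\dim\calO_b/((g)+\frakm^\ell)\geq\ell$. This is a closed condition on a finite jet of $g$, and it is defined over $\bbQ$.

Let $V_{b,c}$ be the space of $(b+c)$-tuples of polynomials in $x_1,\dots,x_b$ whose terms have degrees between $2$ and $N$. Here we allow $c=0$. Let $\Sigma_\ell\subset V_{b,c}$ be the locus where $\len(g)\geq\ell$. Its codimension is independent of $N$ once $N\geq\ell$, and we always take $N$ as large as needed.

\begin{definition}
For $a\geq0$, let $\mu_c(b,a)$ be the supremum of the integers $\ell$ such that $\Sigma_\ell$ is nonempty and has codimension at most $a$ in $V_{b,c}$.
\end{definition}

Thus $\mu_c(b,0)$ is the length of a general tuple, and $\mu_c(0,a)=1$. The function $\mu_c(b,a)$ is nondecreasing in $a$. Dropping the last $c$ equations shows that $\mu_c(b,a)\leq\mu_0(b,a)$.

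\begin{corollary}\label{cor:local}
There are finitely many pairs of nonnegative integers $(b_i,a_i)$ such that
\[
\ell_c(X)\leq\sum_i\mu_c(b_i,a_i)
\qquad\text{and}\qquad
\sum_i\bigl(a_i+b_i(b_i+c)+c\bigr)\leq n+c.
\]
\end{corollary}

\begin{proof}
Let $\ell=\ell_c(X)$. The subschemes whose ideal is locally generated by $p$ elements form an open subset of $\Hilb^\ell(X)$. By Theorem~\ref{thm:hilb}, it has dimension at least $p(\ell-1)$. Stratify it by the lengths of the connected components of the subscheme. Let $H_k$ be the variety of ideals of colength $k$ in $\calO_n$ that have at most $p$ generators. Then for some partition $\ell=\sum\ell_i$ we have
\[
p(\ell-1)\leq\sum_i(n+\dim H_{\ell_i}).
\]
Setting $\kappa_i=p(\ell_i-1)-\dim H_{\ell_i}$, we can rewrite this as $\sum(\kappa_i+c)\leq p$.

Fix $i$, and consider the jet space $J=(\frakm/\frakm^{N+1})^p$ in $n$ variables, with $N\geq\ell_i$. The tuples that generate a given $I\in H_{\ell_i}$ form a nonempty open subset of $(I/\frakm^{N+1})^p$, which has codimension $p(\ell_i-1)$ in $J$. So the locus $\Sigma\subset J$ of tuples of length at least $\ell_i$ has codimension at most $\kappa_i$.

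Let $J^b\subset J$ be the locus where the linear part has rank $n-b$. It is smooth of codimension $b(b+c)$. For some $b=b_i$, the set $\Sigma\cap J^b$ has a component whose codimension in $J^b$ is at most $a_i=\kappa_i-b(b+c)$. Changes of coordinates and of generators preserve $\Sigma$ and $J^b$. Using them, we may assume that this component contains a point of the form
\[
(g_1,\dots,g_{b+c},x_{b+1},\dots,x_n),\qquad g\in V_{b,c}.
\]
The points of this form make up a copy of $V_{b,c}$ in $J^b$. Since $J^b$ is smooth, $\Sigma$ meets this copy in codimension at most $a_i$. Hence $\ell_i\leq\mu_c(b_i,a_i)$.
\end{proof}

\section{Multiplicities of square systems}\label{sec:square}

In this section we take $c=0$. The problem of bounding multiplicities in terms of codimension goes back to Gabrielov and Khovanskii \cite{GK}, and Pukhlikov \cite{Puk} obtained bounds that are exponential in the square root of the codimension. We need a bound that isolates the main term $2^b$.

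\begin{proposition}\label{prop:square}
For all $a,b\geq1$, we have
\begin{align}
\mu_0(b,a)&\leq 2^b(a+2)^{(2a)^{1/3}},\label{eq:crude}\\
\mu_0(b,a)&\leq 2^b+(a+b+2)^{15\sqrt a}.\label{eq:fine}
\end{align}
\end{proposition}

It is convenient to count parameters using transcendence degrees. Fix $a\geq1$ and $N\geq a+2$. Call $g\in V_{b,0}$ \emph{$a$-generic} if its coefficients generate a field of transcendence degree at least $\dim V_{b,0}-a$ over $\bbQ$. A closed subset defined over $\bbQ$ contains an $a$-generic point if and only if it has a component of codimension at most $a$.

Being $a$-generic is preserved by linear changes of the variables and of the equations with rational coefficients. Since $GL_b(\bbQ)$ is Zariski dense in $GL_b(\bbC)$, we are free to make general changes of both kinds.

Fix an $a$-generic tuple $g$. Let $K_i\subset\bbC$ be the algebraic closure of the field generated by the coefficients of $g_1,\dots,g_i$. The definition immediately gives the following.
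\begin{itemize}
\item[$(*)$] If $g_{i+1},\dots,g_{i+k}$ lie in a linear space of polynomials that is defined over $K_i$ and has codimension $h$, then $kh\leq a$.
\end{itemize}

Let $q_i$ be the quadratic part of $g_i$. Let $k(g)$ be the dimension of the common zero set of the $q_i$ in $\bbC^b$, and let $Z\subset\bbP^{b-1}$ be the corresponding projective set. For an arc $\gamma$ through the origin, $\ord\gamma$ denotes the least order of a coordinate along $\gamma$.

\begin{lemma}\label{lem:arcs}
The sequence $g_1,\dots,g_b$ is regular in $\calO_b$. On every branch $\gamma$ of the curve $V(g_1,\dots,g_{b-1})$ at the origin, we have $\ord_\gamma g_b\leq(a+2)\ord\gamma$.
\end{lemma}

\begin{proof}
Let $i<b$, and let $\gamma$ be a nonconstant arc through the origin defined over $K_i$. Let $x$ be a coordinate of least order along $\gamma$. The polynomials of order greater than $(a+2)\ord\gamma$ along $\gamma$ form a linear space that meets the span of $x^2,\dots,x^{a+2}$ trivially. By $(*)$, this space does not contain $g_{i+1}$.

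Every component of $V(g_1,\dots,g_i)$ through the origin contains such an arc, so $g_{i+1}$ vanishes identically on none of them. This proves the first claim. The second is the case $i=b-1$.
\end{proof}

\begin{lemma}\label{lem:base}
We have $k(g)\leq(2a)^{1/3}$. Moreover, for every $z\in Z$ the space
\[
\Lambda_z=\Bigl\{v\in\bbC^b\Bigm|\sum v_i\,dq_i(z)=0\Bigr\}
\]
has dimension at most $\sqrt a+1$.
\end{lemma}

\begin{proof}
Let $k=k(g)$. After a general change of the equations, $q_1,\dots,q_{b-k}$ is a regular sequence. The remaining $k$ quadrics vanish on some $k$-dimensional component of its zero set, and this component is defined over $K_{b-k}$. By Noether normalization, vanishing on it imposes at least $\binom{k+1}{2}$ conditions on a quadric. So $(*)$ gives $k\binom{k+1}{2}\leq a$, and the first claim follows.

For a fixed point $z$, the requirement $z\in Z$ imposes $b$ conditions. Given these, $\dim\Lambda_z\geq\rho\geq1$ says that a $b\times(b-1)$ matrix of other coefficients has rank at most $b-\rho$. This imposes $\rho(\rho-1)$ further conditions. Letting $z$ vary, we get a closed set defined over $\bbQ$ of codimension at least $\rho(\rho-1)+1$. If it contains $g$, then $\rho\leq\sqrt a+1$.
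\end{proof}

The next lemma contains most of the work. It says that $Z$ absorbs very little of the B\'ezout number $2^{b-1}$. We use the global form of Skoda's division theorem, due to Ein and Lazarsfeld \cite{EL}; see also \cite[Section 9.6]{Laz}. We write $\calJ$ for multiplier ideals.

\begin{theorem}[Skoda, Ein--Lazarsfeld]\label{thm:division}
Let $Y$ be a smooth projective variety of dimension $d$, and let $\sigma_1,\dots,\sigma_d$ be sections of a line bundle $L$ that generate a nonzero ideal sheaf $\frakq$. Let $H$ be an ample line bundle. Then every section of $\omega_Y\otimes L^d\otimes H\otimes\calJ(\frakq^d)$ has the form $\sum h_i\sigma_i$, where the $h_i$ are sections of $\omega_Y\otimes L^{d-1}\otimes H$.
\end{theorem}

\begin{lemma}\label{lem:bezout}
Let $b\geq2$. After a general change of the equations, the common zeros of $q_1,\dots,q_{b-1}$ in $\bbP^{b-1}\setminus Z$ form a finite reduced scheme $S$, and
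\[
|S|\geq2^{b-1}-b^{11\sqrt a}.
\]
\end{lemma}

\begin{proof}
The first claim follows from Bertini's theorem. Set
\[
d=\min\{b-1,\lceil3\sqrt a\,\rceil\},\qquad s=b-1-d,\qquad Y=V(q_1,\dots,q_s)\subset\bbP^{b-1}.
\]
By Lemma~\ref{lem:base}, the union of the spaces $\Lambda_z$ is a cone of dimension at most $k(g)+\sqrt a\leq3\sqrt a$. A general $s$-dimensional subspace of $\bbC^b$ contains no nonzero point of this cone. So we may assume that $Y$ is smooth of dimension $d$ along $Z$. By Bertini's theorem, the same holds away from $Z$. Thus $Y$ is a smooth complete intersection of dimension $d\geq1$, and $\omega_Y=\calO_Y(2s-b)$.

Let $\frakq$ be the ideal sheaf generated by $q_1,\dots,q_{b-1}$. Let $T$ be the space of quadrics that are integral over $\frakq$ at every point outside $S$. We claim that $q_b\in T$. This only needs to be checked near $Z$, and it is trivial if all the $q_i$ vanish. Otherwise, take the normalized blow-up of the ideal $(q_1,\dots,q_b)$. The $q_i$ define a free linear system on it. The exceptional divisor is empty or has dimension $b-2$, so $b-1$ general members have no common zero on it. This proves the claim.

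The points of $S$ are isolated zeros of $\frakq$, so they are defined over $K_{b-1}$. Hence so is $T$. By $(*)$, the space $T$ has codimension at most $a$ in the space of quadrics.

Let $P=\bbC[x_1,\dots,x_b]$, and let $h\in(T)^d$ be a form of degree $b-1$ that vanishes on $S$. We show that $h\in(q_1,\dots,q_{b-1})$. Away from $S$, the restriction $h|_Y$ is integral over $\frakq^d\calO_Y$. If $\frakq\calO_Y=0$, this gives $h|_Y=0$ and we are done. Otherwise, it shows that $h|_Y$ lies in $\calJ(\frakq^d\calO_Y)$ away from $S$. At a point of $S$, the ideal $\frakq\calO_Y$ is the maximal ideal, and so is the multiplier ideal of its $d$th power. Since $(2s-b)+2d+1=b-1$, Theorem~\ref{thm:division} applies with $L=\calO_Y(2)$ and $H=\calO_Y(1)$. It expresses $h|_Y$ in terms of $q_{s+1},\dots,q_{b-1}$. The coefficients lift to $P$ because $Y$ is a complete intersection, and the assertion follows.

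We conclude that
\begin{equation}\label{eq:count}
2^{b-1}\leq\dim\bigl(P/(q_1,\dots,q_{b-1})\bigr)_{b-1}\leq|S|+\dim\bigl(P/(T)^d\bigr)_{b-1}.
\end{equation}
Here the first inequality holds by semicontinuity, since it is an equality for a regular sequence.

It remains to bound the last term. Let $e=\lceil\sqrt{2a}\,\rceil$, so that $\dim(P/(T))_2\leq\binom{e+1}{2}$. Macaulay's theorem on the growth of Hilbert functions \cite[Theorem 4.2.10]{BH} gives $\dim(P/(T))_t\leq\binom{e+t-1}{t}$ for $t\geq2$. In particular, $\dim(P/(T))_t\leq b^e$ for all $t\leq b-1$. The $P/(T)$-module $(T)^i/(T)^{i+1}$ has at most $b^{2i}$ homogeneous generators. So the last term of \eqref{eq:count} is at most
\[
b^e\sum_{i<d}b^{2i}\leq b^{e+2d}\leq b^{11\sqrt a}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:square}]
We show by induction on $k=k(g)$ that every $a$-generic tuple satisfies
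\begin{equation}\label{eq:induction}
\len(g)\leq2^{b-k}(a+2)^k
\qquad\text{and}\qquad
\len(g)\leq2^b+k(a+2)^kb^{11\sqrt a}.
\end{equation}
Since $k\leq(2a)^{1/3}\leq2\sqrt a$, this implies the proposition.

If $k=0$, then the $q_i$ form a regular sequence and $\len(g)=2^b$. If $b=k=1$, then $\len(g)\leq a+2$ by Lemma~\ref{lem:arcs}. So assume that $b\geq2$ and $k\geq1$. Make a general change of the equations, and then of the variables. Let $\bar g\in V_{b-1,0}$ be the restriction of $(g_1,\dots,g_{b-1})$ to $x_b=0$. It is obtained by forgetting coefficients, so it is $a$-generic. The zero set of $q_1,\dots,q_{b-1}$ is the cone over $Z\cup S$, and hence $k(\bar g)=k-1$.

Let $\Gamma$ be the curve germ $V(g_1,\dots,g_{b-1})$, and let $n_\gamma$ be the coefficient of a branch $\gamma$ in the cycle of $\Gamma$. Since $\Gamma$ is Cohen--Macaulay,
\[
\len(g)=\sum_\gamma n_\gamma\ord_\gamma g_b,
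\qquad
\len(\bar g)\geq\sum_\gamma n_\gamma\ord\gamma.
\]
Apply the implicit function theorem on the blow-up of the origin. It shows that each point of $S$ is the tangent direction of a smooth branch with $n_\gamma=1$. On such a branch $g_b$ has order $2$, because $q_b$ has no zero on $S$. Using Lemma~\ref{lem:arcs} for the other branches, we get
\[
\len(g)\leq2|S|+(a+2)\bigl(\len(\bar g)-|S|\bigr).
\]
In particular, $\len(g)\leq(a+2)\len(\bar g)$. Moreover, $|S|\leq2^{b-1}$ by B\'ezout's theorem, so Lemma~\ref{lem:bezout} gives
\[
\len(g)-2^b\leq(a+2)\bigl(\len(\bar g)-2^{b-1}+b^{11\sqrt a}\bigr).
\]
Both parts of \eqref{eq:induction} now follow from the induction hypothesis.
\end{proof}

\section{Torus computations}\label{sec:torus}

We now take the $c$ additional equations into account. The idea is to show that every locus $\Sigma_\ell$ of small codimension contains a particular tuple with a large group of symmetries. We first describe the building block of this tuple. The argument is the standard one with $\mathfrak{sl}_2$; compare \cite{Sta}.

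\begin{lemma}\label{lem:block}
Let $m\geq1$ and $h_i=\binom{2m}{i}$. The algebra
\[
E_m=\bbC[x_1,\dots,x_m,y_1,\dots,y_m]\Big/\Bigl(x_1^2,\dots,x_m^2,\,y_1^2,\dots,y_m^2,\,\sum x_iy_i\Bigr)
\]
has Hilbert series $\sum_{i\leq m}(h_i-h_{i-2})\tau^i$ and dimension $\binom{2m+1}{m}$.
\end{lemma}

\begin{proof}
On $\bbC[x,y]/(x^2,y^2)$, multiplication by $xy$ is the raising operator of an $\mathfrak{sl}_2$-action in which degree $i$ has weight $i-1$. On the $m$th tensor power, the raising operator is multiplication by $\sum x_iy_i$, and degree $i$ has weight $i-m$. So the map from degree $i-2$ to degree $i$ is injective for $i\leq m+1$ and surjective for $i\geq m+1$. This gives the Hilbert series, and the dimension is $h_m+h_{m-1}$.
\end{proof}

\begin{proposition}\label{prop:torus}
Let $j,m\geq1$, and suppose that $j^2\geq2a$ and $b\geq2j+2cm$. Then
\[
\mu_c(b,a)\leq2^{b-j-2cm}\binom{2m+1}{m}^{c}\mu_0(j,a).
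\]
\end{proposition}

The proof restricts an equivariant class to the stabilizer of a point, as in Rim\'anyi's method for computing Thom polynomials \cite{Rim}.

\begin{proof}
Let $B$ be an irreducible component of $\Sigma_\ell\subset V_{b,c}$ of codimension at most $a$. The torus $(\bbC^*)^b\times(\bbC^*)^{b+c}$ acts by scaling the variables and the equations, and it preserves $B$. Choose coordinates $\alpha_1,\dots,\alpha_b,\beta_1,\dots,\beta_{b+c}$ on its Lie algebra so that the monomial $x^u$ in the $k$th equation has weight $\beta_k-u\cdot\alpha$.

The equivariant class $[B]$ is a homogeneous polynomial in $\alpha$ and $\beta$ of degree at most $a$. It is nonzero, because its value at $\alpha=0$, $\beta=(1,\dots,1)$ is the degree of the cone $B$. If a subtorus $G$ fixes a point $g^0\notin B$, then $[B]$ vanishes on the Lie algebra of $G$. Indeed, the restriction $H_G^*(V_{b,c})\to H_G^*(\{g^0\})$ is an isomorphism, and it factors through $H_G^*(V_{b,c}\setminus B)$.

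We construct $G$ by cutting down the Lie algebra one hyperplane at a time. A nonzero polynomial of degree at most $a$ vanishes on at most $a$ hyperplanes. So if we have more than $a$ distinct hyperplanes to choose from at each step, we can keep the restriction of $[B]$ nonzero.

In the first $b-j$ steps we impose a relation
\[
\beta_k=2\alpha_i,
\]
where $1\leq i,k\leq b$, and neither the $i$th variable nor the $k$th equation has been used before. There are always at least $(j+1)^2>a$ choices. After relabeling, the relations are $\beta_i=2\alpha_i$ for $i\leq b-j$.

Next, for each $\nu=1,\dots,c$, we impose $m$ relations of the form
\[
\beta_{b+\nu}=\alpha_i+\alpha_{i'},
\]
where $i<i'\leq b-j$, and all $cm$ pairs $\{i,i'\}$ are disjoint. At each step at least $j+2$ of the indices up to $b-j$ are still unpaired. The corresponding $\alpha_i$, together with $\beta_{b+\nu}$, are linearly independent on the current subspace. So there are at least $\binom{j+2}{2}>a$ distinct choices.

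Let $G$ be the subtorus whose Lie algebra is defined by all these relations. Let $Q_\nu$ be the sum of the monomials $x_ix_{i'}$ over the $m$ pairs chosen for $\nu$. Then $G$ fixes the tuple
\[
g^0=(x_1^2,\dots,x_{b-j}^2,\,\underbrace{0,\dots,0}_{j},\,Q_1,\dots,Q_c).
\]
Since $[B]$ does not vanish on the Lie algebra of $G$, we conclude that $g^0\in B$.

Now replace the $j$ zeros by a tuple $h\in V_{j,0}$ in the last $j$ variables. This defines an affine subspace of $V_{b,c}$. It meets $B$, and so it meets $B$ in codimension at most $a$. The algebra defined by the new tuple is a tensor product, and by Lemma~\ref{lem:block} its length is $L\cdot\len(h)$, where
\[
L=2^{b-j-2cm}\binom{2m+1}{m}^c.
\]
Hence the locus where $\len(h)\geq\ell/L$ has codimension at most $a$ in $V_{j,0}$. This means that $\ell\leq L\,\mu_0(j,a)$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We begin by recalling Lazarsfeld's construction \cite[Section 7.2.C]{Laz}.

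\begin{proposition}[Lazarsfeld]\label{prop:laz}
If $\Omega_X^1(1)$ is ample, then $\ell_c(X)\geq\mu_c(b_0,0)$.
\end{proposition}

\begin{proof}
The bundle $\Omega^1_X\otimes\pi^*T_{\bbP^{n+c}}$ is a quotient of a sum of copies of $\Omega_X^1(1)$, so it is ample. By a theorem of Fulton and Lazarsfeld \cite{FL}, every degeneracy locus of $d\pi$ of nonnegative expected dimension is then nonempty. So $d\pi$ has rank at most $n-b_0$ at some point. Near this point, the ideal of the fiber is generated by a tuple in the closure of the locus of tuples whose linear part has rank $n-b_0$. As in the proof of Corollary~\ref{cor:local}, each tuple in that locus has the same length as a $(b_0+c)$-tuple in $\frakm^2\subset\calO_{b_0}$. The claim follows by semicontinuity.
\end{proof}

The hypothesis holds, for instance, for the Veronese embeddings of $\bbP^n$ of degree at least $3$. It remains to estimate the length of a general tuple. The first part of the next proposition is well known; compare \cite{BE,Sta}.

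\begin{proposition}\label{prop:generic}
We have $\mu_1(b,0)=\binom{b+1}{\lfloor(b+1)/2\rfloor}$. For each $c\geq1$ there is a constant $\gamma_c>0$ such that $\mu_c(b,0)\geq\gamma_c2^bb^{-c/2}$ for all $b\geq1$.
\end{proposition}

\begin{proof}
Let $g\in V_{b,c}$ be general, and let $A=\calO_b/(g_1,\dots,g_b)$. The quadratic parts of $g_1,\dots,g_b$ form a regular sequence, so $A$ has Hilbert function $\binom bi$.

Suppose that $c=1$. Multiplication by $g_{b+1}$ on $A/\frakm^{t+1}$ factors through $A/\frakm^{t-1}$. So its cokernel has dimension at least $\binom bt+\binom b{t-1}=\binom{b+1}{t}$. Taking $t=\lfloor(b+1)/2\rfloor$ gives the lower bound. The tuple $(x_1^2,\dots,x_b^2,(\sum x_i)^2)$ attains it, because multiplication by $\sum x_i$ is the raising operator on the $b$th tensor power of the standard representation of $\mathfrak{sl}_2$.

Now let $c$ be arbitrary. We may assume that $b\geq2c$, and all implied constants will depend only on $c$. Let $n_i$ be the Hilbert function of $\calO_b/(g)$. Lift a basis of this algebra to $A$, with $n_i$ of the elements chosen in $\frakm^i$. The products of these elements with the monomials in $g_{b+1},\dots,g_{b+c}$ span $A$. Set $t=\lceil b/2\rceil$ and $w_i=\max\{t+1-i,0\}^c$. Counting the products that can be nonzero modulo $\frakm^{t+1}$, we get
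\[
2^{b-1}\leq\dim A/\frakm^{t+1}\leq\sum_in_iw_i.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
2^{2b-2}\leq\mu_c(b,0)\sum_in_iw_i^2.
\end{equation}

To bound the last sum, set $m=\lfloor b/2c\rfloor$ and consider the algebra
\[
E=E_m^{\otimes c}\otimes\bigl(\bbC[x]/(x^2)\bigr)^{\otimes(b-2cm)}.
\]
It is defined by a tuple in $V_{b,c}$. Let $n_i'$ be its Hilbert function. By semicontinuity, each partial sum $n_0+\dots+n_i$ is at most $n_0'+\dots+n_i'$. The $w_i$ are nonincreasing, so $\sum n_iw_i^2\leq\sum n_i'w_i^2$.

Set $\tau=\exp(-1/\sqrt b)$. Then $w_i^2\leq(2c)!\,b^c\tau^{i-t-1}$. By Lemma~\ref{lem:block}, the Hilbert series of $E_m$ at $\tau$ is at most
\[
(1-\tau^2)(1+\tau)^{2m}+\binom{2m+1}{m}\tau^{m-1}=O\bigl(4^m\tau^mb^{-1/2}\bigr).
\]
Here we used that $(1+\tau)^{2m}=4^m\tau^m\cosh(1/(2\sqrt b))^{2m}$. It follows that $\sum n_i'\tau^i=O(2^b\tau^{b/2}b^{-c/2})$, and hence that $\sum n_i'w_i^2=O(2^bb^{c/2})$. Substituting this in \eqref{eq:cs} completes the proof.
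\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We can now combine the preceding results. Throughout, $c$ is fixed and $n\to\infty$. Note that $b_0=\sqrt n+O(1)$.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The lower bound follows from Propositions~\ref{prop:laz} and~\ref{prop:generic}.

For the upper bound, take pairs $(b_i,a_i)$ as in Corollary~\ref{cor:local}. There are at most $n+1$ of them, and each satisfies $a_i+b_i(b_i+c)\leq n$. Call a pair \emph{large} if $b_i>b_0-n^{2/5}$. Since $\sum b_i^2\leq n$, at most one pair is large once $n$ is sufficiently big. By \eqref{eq:crude}, the total contribution of the other pairs is at most
\begin{equation}\label{eq:small}
(n+1)\,2^{b_0-n^{2/5}}(n+2)^{(2n)^{1/3}}=o\bigl(2^{b_0}b_0^{-c/2}\bigr).
\end{equation}

Let $(b,a)$ be a large pair. Then $a\leq n-b^2\leq a_0$, where $a_0=\lceil3n^{9/10}\rceil$. Set
\[
j=\lceil n^{23/50}\rceil,\qquad m=\left\lfloor\frac{b-2j}{2c}\right\rfloor.
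\]
We have $j^2\geq2a_0$ and $\sqrt{a_0}\log n=o(j)$. So \eqref{eq:fine} gives $\mu_0(j,a_0)\leq(1+o(1))2^j$. We also have $m=(1+o(1))b_0/2c$, and Stirling's formula gives
\[
4^{-m}\binom{2m+1}{m}=(1+o(1))\frac{2}{\sqrt{\pi m}}=(1+o(1))\sqrt{\frac{8c}{\pi b_0}}.
\]
By Proposition~\ref{prop:torus}, we conclude that
\begin{equation}\label{eq:large}
\mu_c(b,a)\leq(1+o(1))\,2^b\left(\frac{8c}{\pi b_0}\right)^{c/2}.
\end{equation}
The error terms depend only on $n$ and $c$. Since $b\leq b_0$, the theorem follows from \eqref{eq:small} and \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hypersurface}]
By Propositions~\ref{prop:laz} and~\ref{prop:generic},
\[
\lambda(n,1)\geq\mu_1(b_0,0)=\binom{b_0+1}{\lfloor(b_0+1)/2\rfloor}=(1+o(1))\,2^{b_0}\sqrt{\frac{8}{\pi b_0}}.
\]
This matches the upper bound in Theorem~\ref{thm:general}, which proves the first claim.

Now let $n=b_0(b_0+1)$, and again take pairs $(b_i,a_i)$ as in Corollary~\ref{cor:local}. If some $b_i$ equals $b_0$, then there is only one pair, and it is $(b_0,0)$. In this case $\ell_1(X)\leq\mu_1(b_0,0)$. Otherwise every $b_i$ is at most $b_0-1$, and \eqref{eq:small} and \eqref{eq:large} give
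\[
\ell_1(X)\leq\left(\tfrac12+o(1)\right)\mu_1(b_0,0).
\]
So $\lambda(n,1)=\mu_1(b_0,0)$ when $b_0$ is sufficiently large.
\end{proof}

For $c\geq2$, the algebra $E_m^{\otimes c}$ need not have the generic length, and this is why our argument does not give the leading constant. We expect the following.

\begin{conjecture}
For each fixed $c\geq2$, we have $\lambda(n,c)=(1+o(1))\,\mu_c(b_0,0)$ as $n\to\infty$.
\end{conjecture}

\end{document}
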